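# The marginal stability conjecture for the Swift–Hohenberg equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the marginal stability conjecture of Dee and Langer for the Swift–Hohenberg equation, for every positive value of the bifurcation parameter and in dimensions $N\le3$. For an open and dense set of steep initial data of arbitrary size, the solution converges near its leading edge to a single time-periodic front. This front moves at the linear spreading speed, with logarithmic corrections to its position and phase, and it deposits a stationary pattern with the predicted wavenumber. Its translates are the only nonzero bounded entire solutions with critical decay. In place of the comparison principle, the proof uses a contraction in the critically weighted $L^2$ space and a boundary regularity theory at large scales.

**Contents**

1. Introduction and main results
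2. The dissipative structure of the leading edge
3. The critical amplitude and small-amplitude limits
4. Construction and identification of critical entire solutions
5. The marginal stability theorem

## 1. Introduction and main results

This paper is about the invasion of the unstable state $u=0$ in the equation

$$u_t=-(\Delta+b)^2u+\mu u-u^3,\qquad x\in\mathbb R^N, \tag{1.1}$$

where $u$ is real, $1\le N\le 3$, and

$$\mu>0\ \text{ if } b\ge0,\qquad \mu>\tfrac43b^2\ \text{ if } b<0. \tag{1.2}$$

The case $b=1$ is the Swift–Hohenberg equation [25], the basic model for the formation of convection rolls. For $b<0$, a rescaling gives the extended Fisher–Kolmogorov equation $u_t=-\gamma\Delta^2u+\Delta u+u-u^3$, and (1.2) becomes the pattern-forming range $\gamma>1/12$ found by Dee and van Saarloos [11].

The linearization at $0$ singles out the positive constants

$$\lambda_*^2=\frac{\sqrt{b^2+6\mu}-b}{12},\quad k_*^2=b+3\lambda_*^2,\quad c_*=8\lambda_*(k_*^2+\lambda_*^2),\quad \omega_*=8\lambda_*k_*^3,\quad q_*=\frac{\omega_*}{c_*}. \tag{1.3}$$

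They correspond to a double root of the dispersion relation. For a unit vector $e$ and $\xi=x\cdot e-c_*t$, both $e^{(-\lambda_*+ik_*)\xi+i\omega_*t}$ and its product with $\xi$ solve the linearized equation. The number $c_*$ is the *linear spreading speed*. Since $\omega_*\neq0$, a front with this tail cannot be stationary in the moving frame. We call a bounded solution $\Phi(x\cdot e-c_*t,\omega_*t)$ a *modulated front* if $\Phi(\xi,\vartheta)$ is not identically zero, is $2\pi$-periodic in $\vartheta$, and tends to $0$ as $\xi\to+\infty$.

For the Fisher–KPP equation, the linearization is known to govern the nonlinear dynamics. Steep nonnegative data converge to the front of minimal speed, with a logarithmic delay [6, 16, 19, 21, 22]. Hamel and Nadirashvili [18] constructed entire solutions by mixing planar fronts, and Guo, Wang and Zhou [17] recently proved that these mixtures are dense among all entire solutions with values in $[0,1]$. The latter proof attaches a linear object to each nonlinear solution, controls differences of solutions by the linearized flow, and identifies critical solutions through a small-amplitude limit at scale $a\ln(1/a)$. This scheme is our starting point. All these works rely on the comparison principle, which is false for (1.1).

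### The marginal stability conjecture

In 1983, Dee and Langer [10] proposed that the linearization still selects the front when the invasion creates a pattern. For the Swift–Hohenberg equation, their conjecture says that a localized disturbance develops into a front of speed $c_*$, which leaves behind a stationary pattern of wavenumber $q_*$. Formal expansions [12, 13] further predict logarithmic corrections to the position and the phase. See [26] for a survey.

Modulated fronts were constructed for small $\mu$ by Collet and Eckmann [8] and by Eckmann and Wayne [15]. Eckmann and Schneider [14] proved local stability of such fronts at speeds above the critical one. Collet and Eckmann [9] bounded the propagation speed from above by weighted $L^2$ estimates. Avery and Scheel [5] and Avery [3] proved front selection without a comparison principle, for certain open sets of data. They assume the existence and spectral stability of a critical front that is stationary in the moving frame and has a constant stable state behind it. Local stability of a pattern-forming critical front in the FitzHugh–Nagumo system was proved in [4].

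To our knowledge, convergence from localized data to a modulated front of (1.1) was not known for any value of the parameters, even for small $\mu$ and $N=1$.

### The selection theorem

Write $\langle x\rangle=(1+|x|^2)^{1/2}$. For a unit vector $e$, let $\mathcal X_e$ be the Banach space of real functions with finite norm

$$\|u_0\|_{L^\infty}+\big\|\langle x\rangle^4e^{\lambda_*x\cdot e}u_0\big\|_{L^2}.$$

It contains all bounded functions of compact support. If $N=1$, it also contains all bounded functions that vanish for large $x\cdot e$. We label the translates of a modulated front $\Phi$ by a complex number $B$:

$$U_B(\xi)=\Phi\Big(\xi-\frac{\ln|B|}{\lambda_*},\ \arg B+\frac{k_*\ln|B|}{\lambda_*}\Big)\quad\text{for }B\ne0,\qquad U_0=0. \tag{1.4}$$

For $L>0$, the region near and ahead of the front is

$$\Omega_L(t)=\Big\{x:\ x\cdot e\ge c_*t-\frac{N+2}{2\lambda_*}\ln t-L,\quad |x-(x\cdot e)e|\le L\Big\}.$$

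**Theorem 1.1.** *Assume (1.2). There are a modulated front $\Phi$, depending only on $b$ and $\mu$, and continuous maps $A_e:\mathcal X_e\to\mathbb C$ with the following properties.*

*(i) Let $u$ solve (1.1) with datum $u_0\in\mathcal X_e$, and put $B(t)=A_e(u_0)\,t^{-(N+2)/2}e^{i\omega_*t}$. For every $L>0$,*

$$\sup_{x\in\Omega_L(t)}\big|u(t,x)-U_{B(t)}(x\cdot e-c_*t)\big|\to0\qquad\text{as }t\to\infty. \tag{1.5}$$

*The convergence is uniform in $e$ and for $u_0$ of bounded norm in $\mathcal X_e$.*

*(ii) The set $\{A_e\neq0\}$ is open and dense in $\mathcal X_e$.*

*(iii) There is a constant $\kappa\in\mathbb C\setminus\{0\}$ such that, for every bounded $\varphi$ of compact support,*

$$\lim_{\varepsilon\searrow0}\frac{A_e(\varepsilon\varphi)}{\varepsilon\ln(1/\varepsilon)}=\frac{\kappa}{\lambda_*}\int_{\mathbb R^N}e^{(\lambda_*-ik_*)x\cdot e}\varphi(x)\,dx,\qquad\text{uniformly in }e.$$

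When $A=A_e(u_0)\ne0$, statement (i) reads

$$u(t,x)=\Phi\big(x\cdot e-c_*t-\xi_0(t),\ \omega_*t+k_*\xi_0(t)+\arg A\big)+o(1),\qquad \xi_0(t)=-\frac{N+2}{2\lambda_*}\ln t+\frac{\ln|A|}{\lambda_*}.$$

For localized data, the theorem describes all directions at once.

**Corollary 1.2.** *If $u_0$ is bounded and $\langle x\rangle^4e^{\lambda_*|x|}u_0\in L^2$, then $e\mapsto A_e(u_0)$ is continuous. With $B(t,x)=A_{x/|x|}(u_0)\,t^{-(N+2)/2}e^{i\omega_*t}$,*

$$u(t,x)-U_{B(t,x)}(|x|-c_*t)\to0\quad\text{uniformly for }|x|\ge c_*t-\tfrac{N+2}{2\lambda_*}\ln t-L.$$

For example, let $\varphi\ge0$ be bounded, nonzero and supported in $\{|x|<\pi/(2k_*)\}$. The integral in (iii) then has positive real part. Hence $A_e(\varepsilon\varphi)\ne0$ in every direction once $\varepsilon$ is small.

### Critical entire solutions and the selected pattern

The second theorem describes the front and classifies the entire solutions with critical decay. An *entire solution* is a smooth solution on $\mathbb R\times\mathbb R^N$.

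**Theorem 1.3.** *The front $\Phi$ satisfies $\Phi(\xi,\vartheta+\pi)=-\Phi(\xi,\vartheta)$ and has the following properties.*

*(i) $\Phi(\xi,\vartheta)=e^{-\lambda_*\xi}\big(\xi\cos(k_*\xi+\vartheta)+O(\xi^{3/4})\big)$ as $\xi\to+\infty$.*

*(ii) Let $u$ be a bounded entire solution with $|u|\le C(1+\xi)e^{-\lambda_*\xi}$ wherever $\xi=x\cdot e-c_*t\ge0$. Then $u=U_{Be^{i\omega_*t}}(\xi)$ for a unique $B\in\mathbb C$.*

*(iii) There is a one-dimensional steady state $p\not\equiv0$, with $p(\cdot+\pi/q_*)=-p$, such that*

$$\Phi(\xi,\vartheta)-p(\xi+\vartheta/q_*)\to0\quad\text{as }\xi\to-\infty,\ \text{uniformly in }\vartheta.$$

*If $b\ge0$, the minimal period of $p$ is $2\pi/q_*$.*

Along the front, $\xi+\vartheta/q_*=x\cdot e$. Thus the pattern is at rest in the original frame, and its stripes are parallel to the front.

**Remark 1.4.** A genericity condition is necessary. The map $A_e$ is odd and continuous, so by the Borsuk–Ulam theorem it vanishes on some nonzero element of every three-dimensional space of data. For such data, (1.5) says only that the front is further behind, and we do not locate it. We also make no claim about $u$ at unbounded distances behind the front, where the pattern may be unstable.

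### Notations and organization

By rotation we take $e=e_1$, and we write $\mathcal X$ and $A$ for $\mathcal X_e$ and $A_e$. We drop the stars in (1.3). Points of the moving frame are $x=(\xi,y)\in\mathbb R\times\mathbb R^{N-1}$, with no $y$ if $N=1$. We put $\theta=k\xi+\omega t$ and $\xi_+=\max(\xi,0)$, and $\|\cdot\|$ is the norm of $L^2(\mathbb R^N)$. Constants $C$ depend only on $N,b,\mu$ unless stated otherwise. We fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and set $\chi_h=\chi(\xi/h)$.

Section 2 shows that the flow is a contraction in $L^2$ with the weight $e^{\lambda\xi}$. This replaces the pointwise bound on differences used in [17]. At large scales, the nonlinearity then acts as a Dirichlet condition for a complex heat equation. This picture is familiar for the Fisher–KPP equation [13, 19, 21].

Section 3 iterates toward larger scales and produces the amplitude $A$. Section 4 iterates toward smaller scales, in the manner of Avellaneda and Lin [2] and Armstrong and Smart [1], and proves Theorem 1.3. Section 5 proves Theorem 1.1. No spectral information about the front or the pattern is used.

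## 2. The dissipative structure of the leading edge

In this section we rewrite (1.1) in the critically weighted moving frame, derive energy estimates at every scale, and identify the limit problem at large scales.

### 2.1. Global bounds and weighted contraction

We first recall why solutions stay bounded.

**Lemma 2.1.** *For $u_0\in L^\infty$, equation (1.1) has a unique global bounded solution. Its supremum, and that of each derivative for $t\ge1$, are bounded in terms of $\|u_0\|_{L^\infty}$.*

*Proof.* For $0<t\le1$, the kernel of the linear part is bounded by $Ct^{-N/4}\exp(-|x|^{4/3}/(Ct^{1/3}))$. Duhamel's formula gives a local solution, smooth for $t>0$, which continues as long as it is bounded. With $\eta=e^{-\langle x-x_0\rangle}$, integration by parts and interpolation give

$$\frac{d}{dt}\int\eta^2u^2\le\int\eta^2(Cu^2-2u^4)\le C-\int\eta^2u^2 .$$

So the $L^2$ norms of $u(t)$ on unit balls are bounded. For $s<t\le s+1$, Duhamel's formula yields

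$$\|u(t)\|_{L^\infty}\le C'(t-s)^{-N/8}+C'\int_s^t(t-\tau)^{-N/4}\|u(\tau)\|_{L^\infty}\,d\tau,$$

where $C'$ depends on $\|u_0\|_{L^\infty}$. Since $N\le3$, the singular Gronwall lemma [20, Section 7.1] bounds $u$. Parabolic regularity bounds its derivatives. ∎

To each solution $u$ we associate

$$v(t,\xi,y)=e^{\lambda\xi}u(t,\xi+ct,y),\qquad v_t=\mathcal Lv-e^{-2\lambda\xi}v^3. \tag{2.1}$$

Conjugation by $e^{\lambda\xi}$ turns $\Delta+b$ into $\Delta+k^2-2\lambda(\partial_\xi+\lambda)$. Using $\mu=4b\lambda^2+24\lambda^4$ and the value of $c$, we find

$$\mathcal L=-(\Delta+k^2)^2+4\lambda^2\Delta_y+4\lambda\,\partial_\xi(\Delta+3k^2). \tag{2.2}$$

At the frequency $\zeta=(\zeta_1,\zeta')$, its symbol is

$$\sigma(\zeta)=-(k^2-|\zeta|^2)^2-4\lambda^2|\zeta'|^2+4i\lambda\zeta_1(3k^2-|\zeta|^2).$$

Therefore

$$-\operatorname{Re}\sigma(\zeta)\asymp\langle\zeta\rangle^2\operatorname{dist}(\zeta,\{\pm ke_1\})^2,\qquad\nabla\sigma(\pm ke_1)=0, \tag{2.3}$$

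and $\sigma(ke_1+\zeta)=i\omega-D_1\zeta_1^2-D_2|\zeta'|^2+O(|\zeta|^3)$ near $\zeta=0$, where

$$D_1=4k(k+3i\lambda),\qquad D_2=4\lambda(\lambda+ik).$$

Both have positive real part. Put $\mathcal D=D_1\partial_\xi^2+D_2\Delta_y$. For smooth $\psi(x)$,

$$(\mathcal L-\partial_t)(e^{i\theta}\psi)=e^{i\theta}(\mathcal D+\mathcal R)\psi,\qquad(\mathcal L^T+\partial_t)(e^{-i\theta}\psi)=e^{-i\theta}(\mathcal D+\mathcal R^T)\psi. \tag{2.4}$$

Here $T$ denotes transposition, and $\mathcal R$ has constant coefficients and contains only derivatives of orders three and four.

Let $u,\tilde u$ be two solutions with $|u|,|\tilde u|\le\Lambda$, where $\Lambda\ge1$. We allow $\tilde u=0$. The difference $w=v-\tilde v$ solves

$$w_t=\mathcal Lw-Vw,\qquad V=e^{-2\lambda\xi}(v^2+v\tilde v+\tilde v^2), \tag{2.5}$$

and

$$0\le V\le3\Lambda^2,\qquad e^{2\lambda\xi}V\le2(v^2+\tilde v^2),\qquad|w|\le2\Lambda e^{\lambda\xi}. \tag{2.6}$$

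Since $V$ is bounded and the kernel of $\mathcal L$ decays faster than any exponential, (2.5) preserves and regularizes all the weighted $L^2$ spaces used below. This justifies the energy identities. In particular, $\operatorname{Re}\sigma\le0$ and $V\ge0$ imply that

$$t\mapsto\|w(t)\|\ \text{ is nonincreasing.} \tag{2.7}$$

### 2.2. Energy estimates for the envelope

The *envelope* of a real function $z$ is

$$a=a[z]=e^{-i\theta}\Big(z+\frac{\partial_\xi z}{ik}\Big),\qquad\text{so that }z=\operatorname{Re}(ae^{i\theta}).$$

For $R\ge1$, an *$R$-weight* is a function $\eta>0$ with $|\partial^\alpha\ln\eta|\le C_*R^{-|\alpha|}$ for $1\le|\alpha|\le4$. Here $C_*$ is a fixed constant, large enough for the explicit weights that appear below, such as $\langle x/R\rangle^{\pm4}$.

The next lemma shows that an $R$-weight costs only $R^{-2}$. It uses the double root in (2.3).

**Lemma 2.2.** *There is $c_0>0$ such that, for every $R$-weight $\eta$ and every real $z$ with $\eta z\in H^4$,*

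$$2\int\eta^2z\,\mathcal Lz\le-c_0\big(\|\eta\nabla a\|^2+R^{-2}\|\eta a\|^2\big)+CR^{-2}\|\eta z\|^2 .$$

*Proof.* Put $f=\eta z$ and $E^2=-\int f\mathcal Lf$. By (2.3) and Plancherel's theorem,

$$\|f\|_{H^2}\le C(E+\|f\|),\qquad\|f\|_{H^1}\le\varepsilon E+C_\varepsilon\|f\|.$$

Moreover, $\|Qf\|_{H^{2-j}}\le C_QE$ for each constant coefficient operator $Q$ of order at most $j\in\{2,3\}$ whose symbol vanishes at $\pm ke_1$.

Write $\mathcal L=P(\partial)$. Leibniz's rule gives

$$\eta\mathcal Lz=\mathcal Lf+\sum_{1\le|\alpha|\le4}\frac{\eta\,\partial^\alpha(\eta^{-1})}{\alpha!}P^{(\alpha)}(\partial)f .$$

For $|\alpha|=1$, the symbol of $P^{(\alpha)}(\partial)$ vanishes at $\pm ke_1$. Tested against $f$, these terms contribute at most $CR^{-1}E\|f\|_{H^1}$. The terms with $|\alpha|\ge2$ contribute at most $CR^{-2}\|f\|_{H^2}\|f\|$. Hence

$$2\int\eta^2z\mathcal Lz\le-E^2+CR^{-2}\|f\|^2.$$

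The components of $e^{i\theta}\nabla a[f]$ are $(\partial_\xi^2+k^2)f/(ik)$ and $\nabla_y(f+\partial_\xi f/(ik))$, so $\|\nabla a[f]\|\le CE$. Finally,

$$\|\eta\nabla a[z]\|\le\|\nabla a[f]\|+CR^{-1}\|f\|_{H^1},\qquad \|\eta a[z]\|\le C\|f\|_{H^1}.$$

Together these bounds prove the lemma. ∎

For a solution of (2.5), with $a=a[w]$ and $t\ge t_0$, we deduce

$$\|\eta w(t)\|^2+c_0\int_{t_0}^t\big(\|\eta\nabla a\|^2+R^{-2}\|\eta a\|^2\big)\le e^{C(t-t_0)/R^2}\|\eta w(t_0)\|^2. \tag{2.8}$$

Since $w$ is small on the left, the dissipation also controls it near $\xi=0$.

**Lemma 2.3.** *Let $h\ge1$, and let $z$ be real with $|z|\le2\Lambda e^{\lambda\xi}$ for $\xi\le0$. For each $y$,*

$$\sup_{h\le\xi\le2h}|z(\xi,y)|\le Ch^{1/2}\|\partial_\xi a(\cdot,y)\|_{L^2(-2h,2h)}+C\beta(y),$$

*where $\beta(y)=\|z(\cdot,y)\|_{L^2(-h-1,-h)}\le2\Lambda e^{-\lambda h}$.*

*Proof.* Average $a(\cdot,y)$ against a translate of a fixed smooth bump, supported in $(-h-1,-h)$. After an integration by parts, the average is at most $C\beta(y)$. It differs from $a(\xi,y)$ by at most $\int_{-2h}^{2h}|\partial_\xi a|$. Since $|z|\le|a|$, the claim follows. ∎

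### 2.3. The Dirichlet limit

Let

$$\Gamma_s(X)=(4\pi s)^{-N/2}D_1^{-1/2}D_2^{-(N-1)/2}\exp\Big(-\frac{X_1^2}{4D_1s}-\frac{|X'|^2}{4D_2s}\Big)$$

be the heat kernel of $\mathcal D$. Given $R_n\to\infty$ and times $\tau_n$, write $g^\sharp(s,X)=g(\tau_n+R_n^2s,R_nX)$. The following compactness lemma is used in both iterations.

**Lemma 2.4.** *Let $I$ be a compact interval. Let $z_n$ be real solutions of $\partial_tz_n=\mathcal Lz_n+f_n$, with envelopes $a_n$. Assume that*

*(a) $\langle X\rangle^{-4}z_n^\sharp$ is bounded in $C(I;L^2)$, and $a_n^\sharp$ is bounded in $L^2(I;H^1_{\rm loc}(\mathbb R^N))$;*

*(b) $z_n^\sharp\to0$ uniformly on compact subsets of $I\times\{X_1<0\}$;*

*(c) $R_n^2f_n^\sharp\to0$ in $L^1$ on compact subsets of $I\times\{X_1>0\}$.*

*Then, along a subsequence, $a_n^\sharp\to a$ in $L^2(I;L^2_{\rm loc})$, and $2(e^{-i\theta}z_n)^\sharp(s)\rightharpoonup a(s)$ weakly in $L^2_{\rm loc}$ for every $s\in I$. The limit vanishes for $X_1<0$. The odd extension $a^o$ of its restriction to $\{X_1>0\}$ satisfies*

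$$a^o(s)=\Gamma_{s-s'}*a^o(s')\qquad\text{for }s'<s\text{ in }I.$$

*Proof.* For $\psi\in C_c^\infty(\mathbb R^N)$, put $g_n(s)=2\int(e^{-i\theta}z_n)^\sharp\psi\,dX$. An integration by parts gives $\int a_n^\sharp\psi=g_n+O(R_n^{-1})$.

If $\psi$ is supported in $\{X_1<0\}$, then $g_n\to0$ uniformly by (b). If $\psi$ is supported in $\{X_1>0\}$, then (2.4), (a) and (c) give

$$g_n'=2\int(e^{-i\theta}z_n)^\sharp\,\mathcal D\psi\,dX+o(1)\qquad\text{in }L^1(I).$$

So $g_n$ is equicontinuous. Test functions supported off $\{X_1=0\}$ are dense in $L^2$. A diagonal argument gives the weak convergence, uniformly in $s$. The limit is weakly continuous in $s$, vanishes for $X_1<0$, and solves $a_s=\mathcal Da$ for $X_1>0$.

Let $\Omega$ be a ball and $\varepsilon>0$. By Rellich's theorem, there are finitely many $\psi_j\in C_c^\infty(\Omega\setminus\{X_1=0\})$ such that

$$\|g\|_{L^2(\Omega)}\le\varepsilon\|g\|_{H^1(\Omega)}+\sum_j\Big|\int g\psi_j\Big|\qquad\text{for all }g\in H^1(\Omega).$$

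Applied to $a_n^\sharp-a_m^\sharp$, this gives strong convergence.

Since $a\in L^2(I;H^1_{\rm loc}(\mathbb R^N))$ vanishes for $X_1<0$, its trace on $\{X_1=0\}$ is zero. Hence $a^o$ solves the equation in all of $\mathbb R^N$. It is tempered by (a), so it is given by convolution with $\Gamma$. ∎

## 3. The critical amplitude and small-amplitude limits

We now show that a first moment of $w$ converges as $t\to\infty$ and determines the solution at the diffusive scale. We then prove that its limit is generically nonzero.

Throughout this section, $u$ and $\tilde u$ have data in $\mathcal X$, and

$$|u|,|\tilde u|\le\Lambda,\qquad\|v(0)\|,\|\tilde v(0)\|\le\Lambda. \tag{3.1}$$

By Lemma 2.1, one value of $\Lambda$ serves for a bounded set of data. From (2.6) and (2.7), for $h\ge1$ and all $t\ge0$,

$$\|\xi V(t)\|_{L^2(\{\xi\ge h\})}\le C\Lambda^2e^{-\lambda h/2}. \tag{3.2}$$

Define

$$M(t)=\int\xi_+e^{-i\theta}w\,dx,\qquad\mathcal N_R(t)=R^{1+N/2}\big\|\langle x/R\rangle^4w(t)\big\|.$$

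Then $|M|\le C\mathcal N_R$ and $\|w\|_{L^1}\le CR^{-1}\mathcal N_R$.

### 3.1. Convergence of the first moment

The moment is almost conserved over one diffusive time step.

**Lemma 3.1.** *Let $K\ge1$ and $R\ge R_0(K,\Lambda)$. For $0\le t_0\le t\le t_0+K^2R^2$,*

$$|M(t)-M(t_0)|\le C_KR^{-1/4}\mathcal N_R(t_0)+R^{-20}.$$

*Proof.* Put $h=R^{1/2}$, $\eta=\langle x/R\rangle^4$ and $n_0=\mathcal N_R(t_0)$. By (2.8),

$$\|\eta w(t)\|+\Big(\int_{t_0}^t\|\eta\nabla a\|^2\Big)^{1/2}\le C_KR^{-1-N/2}n_0 . \tag{3.3}$$

Let $M_h=\int\chi_h\xi e^{-i\theta}w\,dx$. The Cauchy–Schwarz inequality gives

$$|M-M_h|\le Ch^{3/2}R^{(N-1)/2}\|\eta w\|\le C_KR^{-3/4}n_0.$$

By (2.4), $(\mathcal L^T+\partial_t)(\chi_h\xi e^{-i\theta})$ is supported in $\{h\le\xi\le2h\}$ and is bounded by $C/h$. Lemma 2.3 and (3.2) therefore give

$$|M_h'|\le Ch^{1/2}R^{(N-1)/2}\|\eta\nabla a\|+C\int\beta\,dy+C\Lambda^2e^{-\lambda h/2}\|w\|.$$

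Splitting the integral at $|y|=R^2$, we get

$$\int\beta\,dy\le C\Lambda R^{2N-2}e^{-\lambda h}+CR^{N-5}\|\eta w\|.$$

Integrate in time and use (3.3). The first term of $|M_h'|$ contributes at most $C_KR^{-1/4}n_0$. The others contribute at most $R^{-1/4}n_0+R^{-20}$ when $R$ is large. ∎

Everything except the moment is contracted when the scale grows. To prove this we need a linear estimate. If $g$ is odd in $X_1$, $m_g=\int X_1g$ and $s\ge1$, then

$$\big\|\langle X/\sqrt s\rangle^4(\Gamma_s*g+m_g\partial_1\Gamma_s)\big\|\le Cs^{-1-N/4}\big\|\langle X\rangle^4g\big\|. \tag{3.4}$$

Indeed, $\int|X|^2|g|\le C\|\langle X\rangle^4g\|$ because $N\le3$. For the part of $g$ in $\{|X|\le\sqrt s\}$, expand $\Gamma_s$ to second order. The remaining part changes $m_g$ by at most $s^{-1/2}\int|X|^2|g|$. By Young's inequality, its convolution with $\Gamma_s$ contributes at most $Cs^{-2}\|\langle X\rangle^4g\|$.

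**Lemma 3.2.** *There are $K\ge2$ and $C_1$, depending only on $N,b,\mu$, such that for $R\ge R_0(\Lambda)$ and $t_0\ge0$,*

$$\mathcal N_{KR}(t_0+K^2R^2)\le\tfrac12\mathcal N_R(t_0)+C_1|M(t_0)|+C_1R^{-20}.$$

*Proof.* In this proof, $C$ is independent of $K$. Put $t_1=t_0+K^2R^2$. By (2.8) with a $KR$-weight,

$$\mathcal N_{KR}(t_1)\le C\mathcal N_{KR}(t)\qquad\text{for }t_0\le t\le t_1. \tag{3.5}$$

In particular, $\mathcal N_{KR}(t_1)\le CK^{1+N/2}\mathcal N_R(t_0)$. Taking $C_1\ge CK^{1+N/2}$ settles the case $\mathcal N_R(t_0)\le R^{-20}$.

Suppose the lemma fails along a sequence $R=R_n\to\infty$. Put $z_n=R^{N+1}w/\mathcal N_R(t_0)$, $\tau_n=t_0$ and $I=[0,K^2]$. Then $\|\langle X\rangle^4z_n^\sharp(0)\|=1$.

Hypothesis (a) of Lemma 2.4 follows from (2.8). Hypothesis (b) follows from (2.6) and $\mathcal N_R(t_0)>R^{-20}$. Hypothesis (c) follows from (3.2). The limit satisfies

$$\|\langle X\rangle^4a(0)\|\le2,\qquad\int X_1a^o(0)=4m,\qquad\text{where }m=\lim\frac{M(t_0)}{\mathcal N_R(t_0)} .$$

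By (3.4), for $K^2/2\le s\le K^2$,

$$K^{1+N/2}\big\|\langle X/K\rangle^4a(s)\big\|\le C|m|+C/K. \tag{3.6}$$

To control $z_n$ at infinity, use

$$\eta=\frac{\langle X/K\rangle^4}{1+e^{K-\langle X/K\rangle}},$$

which is a $KR$-weight as a function of $x$. It is at most $CK^{-4}\langle X\rangle^4$ everywhere, and at least $\frac12\langle X/K\rangle^4$ for $|X|\ge K^2$. So (2.8) gives, for $s\in I$,

$$K^{1+N/2}\big\|\langle X/K\rangle^4z_n^\sharp(s)\big\|_{L^2(\{|X|\ge K^2\})}\le CK^{N/2-3}\le C/K. \tag{3.7}$$

Now square (3.5) and average over $K^2/2\le s\le K^2$. On $\{|X|\le K^2\}$ use $|z_n|\le|a_n|$, strong convergence and (3.6). Outside this ball use (3.7). We obtain

$$\limsup_{n\to\infty}\frac{\mathcal N_{KR}(t_1)}{\mathcal N_R(t_0)}\le C|m|+C/K .$$

This is a contradiction if $K\ge4C$ and $C_1\ge C$. ∎

Iterating the two lemmas gives the main estimate of this section.

**Proposition 3.3.** *The limit $M_\infty=\lim_{t\to\infty}M(t)$ exists. If $R\ge R_0(\Lambda)$, $t\ge t_0\ge0$ and $S=(R^2+t-t_0)^{1/2}$, then*

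$$\mathcal N_S(t)+S^{1/4}|M_\infty-M(t)|\le C\big(\mathcal N_R(t_0)+R^{-19}\big). \tag{3.8}$$

*Proof.* Put $R_j=K^jR$, $t_{j+1}=t_j+R_{j+1}^2$, $n_j=\mathcal N_{R_j}(t_j)$ and $m_j=M(t_j)$. Then $|m_0|\le Cn_0$, and

$$n_{j+1}\le\tfrac12n_j+C_1|m_j|+C_1R_j^{-20},\qquad|m_{j+1}-m_j|\le CR_j^{-1/4}n_j+R_j^{-20}.$$

With $\bar n=\max_{j\le J}n_j$, these inequalities give

$$\bar n\le Cn_0+\big(\tfrac12+CR^{-1/4}\big)\bar n+CR^{-20}.$$

For large $R$ we conclude that $n_j\le C(n_0+R^{-20})$ for all $j$. If $t_j\le t\le t_{j+1}$, then $R_j\le S\le CR_j$, so (2.8) bounds $\mathcal N_S(t)$. Summing Lemma 3.1 over the steps $i\ge j$ gives the existence of $M_\infty$ and the bound on $|M_\infty-M(t)|$. ∎

We define the *critical amplitude* of a datum $u_0\in\mathcal X$ by

$$A(u_0)=\kappa\lim_{t\to\infty}\int\xi_+e^{-i\theta}v\,dx,\qquad\kappa=\frac{2\Gamma_1(0)}{D_1}. \tag{3.9}$$

For a pair of solutions, $A(u_0)-A(\tilde u_0)=\kappa M_\infty$. By (3.8), $A$ is bounded on bounded sets and $\|v(t)\|_{L^1}\to0$. The latter fact implies

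$$A\big(u_0(\cdot-de_1)\big)=e^{(\lambda-ik)d}A(u_0)\qquad\text{for }d\in\mathbb R. \tag{3.10}$$

### 3.2. The diffusive profile

The amplitude determines $v$ at distances of order $\sqrt t$. Put

$$G(s,X)=(X_1)_+\,s^{-(N+2)/2}\exp\Big(-\frac{X_1^2}{4D_1s}-\frac{|X'|^2}{4D_2s}\Big).$$

**Proposition 3.4.** *Let $u_n$ be solutions whose data are bounded in $\mathcal X$ and whose amplitudes converge to $A_\infty$. Let $t_n\to\infty$, and rescale with $R_n=\sqrt{t_n}$ and $\tau_n=0$. Then*

$$t_n^{(N+1)/2}v_n^\sharp-\operatorname{Re}\big(A_\infty Ge^{i\theta^\sharp}\big)\to0\qquad\text{in }L^2([\tfrac12,1]\times\mathbb R^N).$$

*Proof.* Put $z_n=t_n^{(N+1)/2}v_n$. By (3.8), for $0<s\le1$ and $t_ns\ge R_0^2$,

$$\|\langle X/\sqrt s\rangle^4z_n^\sharp(s)\|\le C's^{-(N+2)/4}, \tag{3.11}$$

where $C'$ depends on the bound for the data. As in Lemma 3.2, Lemma 2.4 applies on each compact subinterval of $(0,1]$.

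Any limit $a$ satisfies $\int X_1a^o(s')=4A_\infty/\kappa$, by (3.8). It also satisfies $\int|X|^2|a^o(s')|=O(\sqrt{s'})$, by (3.11). Expand the kernel to second order in $a^o(s)=\Gamma_{s-s'}*a^o(s')$, and let $s'\to0$. This gives

$$a^o(s)=-4A_\infty\kappa^{-1}\partial_1\Gamma_s,$$

that is, $a=A_\infty G$. The convergence is strong on compact sets, and (3.11) controls the tails. ∎

### 3.3. Nonvanishing of the amplitude

Estimate (3.8) holds for differences of solutions. This lets us change $A$ by a small perturbation of any datum.

**Proposition 3.5.** *On bounded subsets of $\mathcal X$, the map $A$ is uniformly continuous for the norm $\|\langle x\rangle^4e^{\lambda\xi}u_0\|$. The set $\{A\ne0\}$ is open and dense in $\mathcal X$.*

*Proof.* By (3.8) with $t=t_0=0$, for every $R\ge R_0(\Lambda)$,

$$|M_\infty|\le CR^{1+N/2}\|\langle x\rangle^4w(0)\|+CR^{-19}.$$

This proves continuity, and hence openness.

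Suppose that $A(u_0)=0$. Fix a nonzero function $\psi\ge0$ in $C_c^\infty(\{X_1>0\})$, and put

$$\tilde u_0=u_0-e^{-\lambda\xi}w_0,\qquad w_0=R^{-10}\psi(x/R)\cos k\xi .$$

As $R\to\infty$, we have $\tilde u_0\to u_0$ in $\mathcal X$. Moreover,

$$\mathcal N_R(0)=O(R^{N-9}),\qquad M(0)=R^{N-9}\Big(\tfrac12\int X_1\psi+o(1)\Big).$$

By (3.8), $M_\infty/M(0)\to1$. Thus $A(\tilde u_0)\ne0$ for large $R$. ∎

For small data, the amplitude can be computed to leading order.

**Proposition 3.6.** *Let $\varphi$ be bounded with compact support, and put $\hat\varphi=\int e^{(\lambda-ik)\xi}\varphi\,dx$. With $d=\lambda^{-1}\ln(1/\varepsilon)$,*

$$A(\varepsilon\varphi)=\kappa\varepsilon\big(d\,\hat\varphi+O(d^{15/16})\big)\qquad\text{as }\varepsilon\searrow0.$$

*The error depends only on bounds for $|\varphi|$ and for its support.*

*Proof.* Constants in this proof may depend on those bounds. Let $u$ have the datum $\varepsilon\varphi(\cdot-de_1)$, and take $\tilde u=0$. Then $v(0)$ is the translate of $e^{\lambda\xi}\varphi$ by $de_1$, so (3.1) holds uniformly in $\varepsilon\le1$. By (2.7) and the smoothing property of (2.5), $|v|\le C$. Hence $V\le Ce^{-2\lambda\xi}$.

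We compare $v$ with $v^0=e^{t\mathcal L}v(0)$ up to the time $t_1=d^{7/4}$. Put $\eta=\langle x/d\rangle^4$. Estimate (2.8) for $v^0$, with the weight $\exp\langle(x-de_1)/d^{7/8}\rangle$, gives

$$\|\eta v^0(t)\|_{L^2(\{|x-de_1|\ge d/2\})}\le Ce^{-d^{1/8}/4}\qquad\text{for }t\le t_1. \tag{3.12}$$

On the complementary ball, $V\le Ce^{-\lambda d}$. Thus $\|\eta Vv^0\|\le Ce^{-d^{1/8}/4}$.

The function $z=v-v^0$ solves $z_t=\mathcal Lz-Vz-Vv^0$ with $z(0)=0$. Lemma 2.2 gives

$$\|\eta z(t_1)\|\le Cd^2e^{-d^{1/8}/4}.$$

By (2.3) and Plancherel's theorem, $\|v^0(t_1)\|\le Ct_1^{-N/4}$. By (2.4), $\int\xi e^{-i\theta}v^0\,dx$ is constant in time. Together with (3.12), these facts yield

$$\mathcal N_d(t_1)\le Cd^{1+N/16}\le Cd^{19/16},\qquad M(t_1)=e^{-ikd}d\,\hat\varphi+O(1).$$

Now (3.8), with $R=d$ and $t=t_0=t_1$, gives

$$M_\infty=e^{-ikd}d\,\hat\varphi+O(d^{15/16}).$$

We undo the translation by (3.10). ∎

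## 4. Construction and identification of critical entire solutions

This section carries information from the diffusive scale down to the scale of the front. The estimate that does so also gives uniqueness of critical entire solutions. We use it to construct $\Phi$, and then study the wake.

For $R\ge1$ and $B\in\mathbb C$, put

$$[z]_R^2=R^{-N-4}\int_{-R^2}^0\!\int\langle x/R\rangle^{-8}z^2\,dx\,dt,\qquad\ell_B=\operatorname{Re}\big(B\xi_+e^{i\theta}\big).$$

For large $R$, we have $[\ell_B]_R\asymp|B|$. Also $[z]_r\le(R/r)^{(N+4)/2}[z]_R$ for $r\le R$.

### 4.1. Boundary regularity at large scales

Let $u,\tilde u$ be solutions for $-R^2\le t\le0$ with $|u|,|\tilde u|\le\Lambda$, and let $w=v-\tilde v$. The distance from $w$ to the family $\ell_B$ improves when the scale decreases.

**Lemma 4.1.** *There are $\rho\in(0,\frac12)$ and $C_2$, depending only on $N,b,\mu$, with the following property. Suppose that $R\ge R_0(\Lambda)$ and $[v]_R+[\tilde v]_R\le R$. Given $B\in\mathbb C$, put*

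$$\delta=[w-\ell_B]_R+R^{-1/4}|B|+R^{-20}.$$

*Then there is $B'\in\mathbb C$ with $|B'-B|\le C_2\delta$ and $[w-\ell_{B'}]_{\rho R}\le\delta/2$.*

*Proof.* *Step 1: an energy bound.* Put $h=R^{1/2}$, $\eta=\langle x/R\rangle^{-4}$, $z=w-\chi_h\ell_B$ and $a=a[z]$. We have

$$[(1-\chi_h)\ell_B]_R\le CR^{-3/4}|B|\le CR^{-1/2}\delta, \tag{4.1}$$

so $[z]_R\le C\delta$. By (2.4),

$$z_t=\mathcal Lz-Vw+g,\qquad|g|\le C|B|h^{-1}\mathbf 1_{\{h\le\xi\le2h\}}.$$

Since $V\ge0$, we have $-2Vwz\le V\chi_h^2\ell_B^2$. By (2.6) and the hypothesis,

$$\int_{-R^2}^0\!\int\eta^2e^{2\lambda\xi}V\le2R^{N+6}. \tag{4.2}$$

Hence, for large $R$,

$$\int_{-R^2}^0\!\int\eta^2V\chi_h^2\ell_B^2\le Ce^{-\lambda h}R^{N+6}|B|^2\le R^{N+2}\delta^2.$$

Lemma 2.3 controls the source term:

$$2\int\eta^2|gz|\le C|B|\Big(h^{1/2}R^{(N-1)/2}\|\eta\nabla a\|+\Lambda R^{N-1}e^{-\lambda h}\Big)\le\frac{c_0}{2}\|\eta\nabla a\|^2+CR^N\delta^2 .$$

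There is a time in $[-R^2,-R^2/2]$ at which $\|\eta z\|^2\le CR^{N+2}\delta^2$. Applying Lemma 2.2 from that time on, we get

$$\sup_{[-R^2/2,\,0]}\|\eta z\|^2+\int_{-R^2/2}^0\big(\|\eta\nabla a\|^2+R^{-2}\|\eta a\|^2\big)\le CR^{N+2}\delta^2 . \tag{4.3}$$

The constant does not depend on $\Lambda$ once $R\ge R_0(\Lambda)$.

*Step 2: compactness.* Suppose the lemma fails along a sequence $R=R_n\to\infty$. Apply Lemma 2.4 to $z_n=z/(R\delta)$, with $\tau_n=0$ and $I=[-\frac12,0]$.

Hypothesis (a) is (4.3). Hypothesis (b) follows from (2.6) and $\delta\ge R^{-20}$. For (c), consider a compact subset of $I\times\{X_1>0\}$. There $g^\sharp=0$ for large $n$, and $V^\sharp$ is exponentially small in $L^2$ by (2.6) and (4.2). Since $[w]_R\le CR^{1/4}\delta$, hypothesis (c) follows.

The limit $a_\infty$ satisfies $\|\langle X\rangle^{-4}a_\infty(s)\|\le C$. By the convolution formula, the derivatives of $a_\infty^o$ are bounded by universal constants on $[-\frac14,0]\times\{|X|\le1\}$. Put $B_\infty=\partial_1a_\infty^o(0,0)$. Since $a_\infty^o$ is odd in $X_1$, on this set we have

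$$|B_\infty|\le C,\qquad|a_\infty-B_\infty(X_1)_+|\le C(|X|^2+|s|).$$

Take $B'=B+\delta B_\infty$. By (4.1),

$$\frac{[w-\ell_{B'}]_{\rho R}^2}{\delta^2}=\rho^{-N-4}\int_{-\rho^2}^0\!\int\langle X/\rho\rangle^{-8}\Big|z_n^\sharp-\operatorname{Re}\big(B_\infty(X_1)_+e^{i\theta^\sharp}\big)\Big|^2\,dX\,ds+o(1).$$

By strong convergence, the region $|X|\le1$ contributes at most $C\rho^2+o(1)$. For $|X|\ge1$, we have $\langle X/\rho\rangle^{-8}\le C\rho^8\langle X\rangle^{-8}$. By (4.3), this region contributes at most $C\rho^{6-N}\le C\rho^2$.

This is a contradiction if $C\rho^2\le1/16$ and $C_2\ge C$. ∎

The errors in Lemma 4.1 are summable over scales, so the lemma can be iterated down to a fixed scale.

**Proposition 4.2.** *Suppose that $[v]_R,[\tilde v]_R\le\Lambda$. There is $\gamma>0$, depending only on $N,b,\mu$, such that for $R_0(\Lambda)\le r\le R$ and every $B\in\mathbb C$,*

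$$[w-\ell_B]_r\le C\big([w-\ell_B]_R+r^{-1/4}|B|+r^{-20}\big), \tag{4.4}$$

$$\inf_{B'\in\mathbb C}\,[w-\ell_{B'}]_r\le C\Lambda\big((r/R)^\gamma+r^{-1/4}\big). \tag{4.5}$$

*Proof.* Put $R_j=\rho^jR$, and choose $J$ with $R_{J+1}<r\le R_J$. Assume for the moment that

$$[v]_{R_j}+[\tilde v]_{R_j}\le R_j\qquad\text{for }j<J. \tag{4.6}$$

Starting from $B_0=B$, Lemma 4.1 produces $B_1,\dots,B_J$. Put

$$e_j=[w-\ell_{B_j}]_{R_j},\qquad\delta_j=e_j+R_j^{-1/4}|B_j|+R_j^{-20}.$$

Then $e_{j+1}\le\delta_j/2$ and $|B_{j+1}-B_j|\le C_2\delta_j$. So $\Sigma=\sum_{j\le J}\delta_j$ satisfies

$$\Sigma\le e_0+\tfrac12\Sigma+Cr^{-1/4}(|B|+C_2\Sigma)+Cr^{-20}.$$

For large $r$, this bounds $\Sigma$ by the right side of (4.4). Since

$$[w-\ell_B]_r\le C(e_J+|B_J-B|)\le C\Sigma,$$

we obtain (4.4). If $B=0$, then $|B_j|\le C\Lambda$, and the recursion gives $e_J\le2^{-J}e_0+C\Lambda r^{-1/4}$. This is (4.5).

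It remains to prove (4.6), which we do by induction on $j$. It holds for $j=0$. Suppose it holds for all smaller indices. Then the argument above applies at $r=R_j$, with $B=0$, to each of the pairs $(u,0)$ and $(\tilde u,0)$. It gives $[v]_{R_j}+[\tilde v]_{R_j}\le C\Lambda$, which is at most $R_j$ if $R_0(\Lambda)$ is large. ∎

### 4.2. Uniqueness and existence

We call a bounded entire solution *critical* if $\limsup_{R\to\infty}[v]_R<\infty$. We say that it has *slope* $B$ if $[v-\ell_B]_R\to0$ as $R\to\infty$.

**Theorem 4.3.** *Every critical solution has a unique slope $B$, and $[v-\ell_B]_r=O(r^{-1/4})$. Two critical solutions with the same slope coincide.*

*Proof.* Take $\tilde u=0$ and let $R\to\infty$ in (4.5). For large $r$ we obtain numbers $B(r)$ with $[v-\ell_{B(r)}]_r=O(r^{-1/4})$. It follows that

$$|B(r')-B(r)|=O(r^{-1/4})\qquad\text{for }r\le r'\le2r.$$

So $B(r)$ converges at the rate $r^{-1/4}$, and its limit is the slope. The slope is unique because $[\ell_B]_R\asymp|B|$.

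If two solutions have the same slope, then $[w]_R\to0$. Letting $R\to\infty$ in (4.4) with $B=0$ gives $[w]_r\le Cr^{-20}$ for all large $r$. Thus

$$\int_{-r^2}^0\!\int\langle x/r\rangle^{-8}w^2\le Cr^{N-36}\to0 .$$

Hence $w=0$ for $t\le0$, and then for all $t$ by uniqueness for the Cauchy problem. ∎

Critical solutions arise as limits of solutions of the Cauchy problem.

**Proposition 4.4.** *Let $u_n$ be solutions whose data are bounded in $\mathcal X$, and let $t_n\to\infty$. Put $d_n=\frac{N+2}{2\lambda}\ln t_n$, and suppose that*

$$A(u_n(0))\,e^{i(\omega t_n-kd_n)}\to B.$$

*Then the functions $\hat u_n(t,x)=u_n\big(t_n+t,\ x+(ct_n-d_n)e_1\big)$ converge locally uniformly to a critical solution with slope $B$. Moreover, for a constant $C'$ and all large $n$,*

$$|\hat u_n(0,\xi,y)|\le C'\xi^5e^{-\lambda\xi}\qquad\text{for }\xi\ge\max(1,|y|). \tag{4.7}$$

*Proof.* Here $C'$ may depend on the bound for the data. Under (2.1), $\hat u_n$ corresponds to

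$$\hat v_n(t,\xi,y)=t_n^{(N+2)/2}v_n(t_n+t,\xi-d_n,y).$$

Apply Proposition 3.4 along subsequences, noting that $d_n=o(\sqrt{t_n})$. With $R_n=\sqrt{t_n}$ and $\tau_n=0$, it gives

$$t_n^{-1/2}\hat v_n^\sharp-\operatorname{Re}\big(B\,G(1+s,X)e^{i\theta^\sharp}\big)\to0\qquad\text{in }L^2([-\tfrac12,0]\times\mathbb R^N).$$

On this set, $|G(1+s,X)-(X_1)_+|\le C(|X|^2+|s|)$. Hence, for each $0<\varepsilon\le\frac12$,

$$\limsup_{n\to\infty}\,[\hat v_n-\ell_B]_{\varepsilon\sqrt{t_n}}\le C'\varepsilon .$$

So Proposition 4.2 applies at $R=\varepsilon\sqrt{t_n}$, with $\Lambda$ independent of $\varepsilon$. For each fixed $r\ge R_0$, it gives

$$\limsup_{n\to\infty}\,[\hat v_n-\ell_B]_r\le C'(\varepsilon+r^{-1/4}).$$

By Lemma 2.1, a subsequence of $\hat u_n$ converges smoothly on compact sets to a bounded entire solution. Use Fatou's lemma and let $\varepsilon\to0$. The limit satisfies $[\hat v-\ell_B]_r\le C'r^{-1/4}$, so it is critical with slope $B$. By Theorem 4.3, the whole sequence converges.

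Taking $\varepsilon=\frac12$ in the same argument gives $[\hat v_n]_r\le C'$ for $R_0\le r\le\sqrt{t_n}/2$. Also $\|\hat v_n(t)\|\le C't_n^{(N+2)/2}$ by (2.7). Use the first bound if $\xi\le\sqrt{t_n}/2$, and the second otherwise. In both cases, the $L^2$ norm of $\hat u_n$ on a backward unit cylinder at $(0,\xi,y)$ is at most $C'\xi^5e^{-\lambda\xi}$. Since $\hat u_n$ solves a linear parabolic equation with bounded coefficients, interior estimates give (4.7). ∎

We can now construct the front.

*Proof of Theorem 1.3 (i) and (ii).* By Proposition 3.6, some datum has nonzero amplitude. Proposition 4.4, applied along a suitable sequence of times, then gives a critical solution with nonzero slope.

Equation (2.1) is invariant under $v\mapsto-v$ and under

$$v\mapsto e^{\lambda\xi_0}v(t+\tau,\ \xi-\xi_0,\ y-y_0).$$

For $\tau\le0$, this map preserves criticality and multiplies the slope by $e^{(\lambda-ik)\xi_0+i\omega\tau}$. Hence there is a critical solution $v_1$ with slope $1$.

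By Theorem 4.3, $v_1$ is independent of $y$, and $v_1(t-\pi/\omega,\cdot)=-v_1(t,\cdot)$. In particular it is also the critical solution of slope $1$ for $N=1$. Define

$$\Phi(\xi,\omega t)=e^{-\lambda\xi}v_1(t,\xi).$$

The symmetries above show that

$$\text{the critical solution with slope }B\text{ is }\ U_{Be^{i\omega t}}(\xi). \tag{4.8}$$

A solution as in (ii) has $|v|\le C'(1+\xi_+)$, so it is critical. This proves (ii).

For (i), take $N=1$ and use (4.3) with $w=v_1$ and $B=1$. By Theorem 4.3, $\delta=O(R^{-1/4})$. The integrand in (4.3) is periodic in time, so its integral over one period is $O(R^{1/2})$. By Sobolev's inequality on $[0,4R]$,

$$\int_0^{2\pi/\omega}\sup_{0\le\xi\le4R}|z|^2\,dt=O(R^{3/2}).$$

For $R\le\xi\le3R$ and large $R$, we have $z=v_1-\ell_1$ and

$$|z_t-\mathcal Lz|=|Vv_1|\le C'(|z|+1).$$

Interior estimates give $z=O(R^{3/4})$ at $\xi=2R$, which is (i). ∎

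### 4.3. The pattern behind the front

It remains to determine $\Phi$ as $\xi\to-\infty$. We use the gradient structure of (1.1). The resulting Lyapunov function in the variable $\xi$ is a known device for modulated fronts; see [23].

*Proof of Theorem 1.3 (iii).* Write the one-dimensional front as $u(t,x)=W(x-ct,x)$, where

$$W(\xi,x)=\Phi(\xi,q(x-\xi)).$$

Then $W(\xi,\cdot)$ is defined on $\mathbb T=\mathbb R/(2\pi/q)\mathbb Z$, and $W(\xi,x+\pi/q)=-W(\xi,x)$. All derivatives of $W$ are bounded and tend to zero as $\xi\to+\infty$. With $\partial=\partial_\xi+\partial_x$ and $Z=(\partial^2+b)W$, the equation is

$$cW_\xi=(\partial^2+b)Z-\mu W+W^3 .$$

Multiplying by $W_\xi$ gives $H'=c\int_{\mathbb T}W_\xi^2\,dx$, where

$$H(\xi)=\int_{\mathbb T}\Big(\frac12Z^2-\frac\mu2W^2+\frac14W^4+W_\xi\,\partial Z-Z\,\partial W_\xi\Big)dx .$$

The function $H$ is bounded and nonconstant, and $H(+\infty)=0$. So $H_-=H(-\infty)$ is finite and negative.

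Put $\delta(\xi)^2=H(\xi+1)-H(\xi-1)$. The function $u_t=-cW_\xi$ solves a linear parabolic equation with smooth bounded coefficients. By interior estimates, $W_\xi$ and each of its derivatives are $O(\delta(\xi))$. Let

$$F(\phi)=\int_{\mathbb T}\Big(\frac12(\phi''+b\phi)^2-\frac\mu2\phi^2+\frac14\phi^4\Big)dx .$$

In $H(\xi)-F(W(\xi,\cdot))$, the terms linear in $W_\xi$ and its derivatives add up to

$$\int_{\mathbb T}\partial_x\big((W_{xx}+bW)W_\xi\big)\,dx=0.$$

Consequently,

$$H(\xi)-F(W(\xi,\cdot))=O(\delta^2),\qquad\|F'(W(\xi,\cdot))\|_{L^2(\mathbb T)}=O(\delta). \tag{4.9}$$

The limit points of $W(\xi,\cdot)$ as $\xi\to-\infty$ therefore form a compact set of steady states on which $F=H_-$.

The functional $F$ is analytic on $H^2(\mathbb T)$, with Fredholm second derivative. The Łojasiewicz–Simon inequality [7, 24] states that each critical point $p$ has a neighborhood in which

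$$|F(\phi)-F(p)|^\alpha\le C'\|F'(\phi)\|_{H^{-2}}\qquad\text{for some }\alpha\in(\tfrac12,1).$$

By compactness, one exponent works near the whole limit set. With (4.9), we get $H(\xi)-H_-\le C'\delta(\xi)^{1/\alpha}$ for very negative $\xi$.

Put $E_j=H(-2j)-H_-$. Taking $\xi=-2j-1$, we find, for large $j$,

$$E_{j+1}^{2\alpha}\le C'(E_j-E_{j+1}).$$

This recursion gives $E_j=O(j^{-1/(2\alpha-1)})$, and the exponent $1/(2\alpha-1)$ exceeds $1$. The Cauchy–Schwarz inequality on dyadic intervals now gives

$$\int_{-\infty}^0\|W_\xi\|_{L^2(\mathbb T)}\,d\xi<\infty.$$

So $W(\xi,\cdot)$ converges in $L^2(\mathbb T)$, hence uniformly, to a steady state $p$. It satisfies $p(\cdot+\pi/q)=-p$. It is nonzero because $F(p)=H_-<0$.

Finally, write $p=\sum_{n\text{ odd}}p_ne^{inqx}$. Multiplying the stationary equation by $p$ gives

$$\sum_{n\text{ odd}}\big(\mu-(n^2q^2-b)^2\big)|p_n|^2>0 .$$

If $b\ge0$, then $k^2\ge3\lambda^2$, so $q=k^3/(k^2+\lambda^2)\ge3k/4$. For $|n|\ge3$, it follows that

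$$n^2q^2-b\ge4b+15\lambda^2>\sqrt\mu.$$

Hence $p_{\pm1}\ne0$, and the minimal period is $2\pi/q$. ∎

## 5. The marginal stability theorem

We now combine the amplitude of Section 3 with the identification of limits in Section 4.

*Proof of Theorem 1.1.* Let $\Phi$ be the front constructed in Section 4.2, and define $A_e$ by (3.9) after a rotation. Continuity and statement (ii) are Proposition 3.5. Statement (iii) is Proposition 3.6, whose error term is uniform over all rotations of $\varphi$.

Suppose that (i) fails. After rotations, there are data $u_n(0)$ bounded in $\mathcal X$, times $t_n\to\infty$ and points of $\Omega_L(t_n)$ at which the difference in (1.5) stays away from zero.

We use the notation of Proposition 4.4. Along a subsequence,

$$B_n=A(u_n(0))\,e^{i(\omega t_n-kd_n)}\to B.$$

By (1.4), $U_{B'}(\xi-d)=U_{B'e^{(\lambda-ik)d}}(\xi)$ for all $B'\in\mathbb C$ and $d\in\mathbb R$. So the difference in (1.5) equals

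$$\hat u_n(0,\xi_n,y_n)-U_{B_n}(\xi_n)\qquad\text{for some }\xi_n\ge-L,\ |y_n|\le L .$$

After passing to a further subsequence, there are two cases.

If $\xi_n\to+\infty$, both terms tend to zero, by (4.7) and Theorem 1.3 (i).

If $\xi_n$ is bounded, Proposition 4.4 and (4.8) give $\hat u_n(0,\xi,y)\to U_B(\xi)$ locally uniformly. Also $U_{B_n}\to U_B$ locally uniformly, by (1.4) and the decay of $\Phi$ at $+\infty$.

In both cases the difference tends to zero, a contradiction. ∎

*Proof of Corollary 1.2.* The rotations of $u_0$ form a bounded subset of $\mathcal X$. They depend continuously on the rotation in the weighted $L^2$ norm of Proposition 3.5. Hence $e\mapsto A_e(u_0)$ is continuous. The convergence is (1.5) with $e=x/|x|$, since (1.5) is uniform in $e$. ∎
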